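\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\half}{\frac{1}{2}}
\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\summ}{\mathop{{\sum}^{\star}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Nonvanishing of three fifths of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L(1/2,\chi)\neq 0$ for at least $3/5$ of all primitive Dirichlet characters, ordered by conductor. The proof uses the recently announced Generalized Riemann Hypothesis, and evaluates the mollified moments over conductors of size $Q$ with a mollifier of length $Q^{3/2-\epsilon}$.
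\end{abstract}

\maketitle

%==================================
\section{Introduction}
%==================================

The Generalized Riemann Hypothesis (GRH) states that no Dirichlet $L$-function has a zero with real part greater than $\half$. A proof was announced by Alp\"oge in November 2026, and Liu \cite[Theorem 1.1]{liu} has given a written account, following a shorter arrangement due to Sernau. GRH does not decide whether a given point of the critical line is a zero. In particular, it leaves open the conjecture that $L(\half,\chi)\neq0$ for all primitive characters $\chi$. The standard argument from GRH, through the one-level density of the zeros, gives nonvanishing for half of the characters (see for example \cite{hugrud}). Our purpose is to go well past one half.

We use the mollifier method. Let $W\ge0$ be a fixed smooth function, supported in $[1,2]$ and not identically zero, and fix a parity $\nu\in\{0,1\}$. Write $\langle\,\cdot\,\rangle$ for the average over the primitive characters $\chi \bmod q$ with $\chi(-1)=(-1)^\nu$, where $q$ varies and $\chi$ is counted with weight $W(q/Q)$. For any function $\cM(\chi)$, the Cauchy-Schwarz inequality gives
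\begin{align}
\label{ratio} \big\langle \one_{L(\half,\chi)\neq0}\big\rangle \ge \frac{|\langle L(\half,\chi)\cM(\chi)\rangle|^2}{\langle |L(\half,\chi)\cM(\chi)|^2\rangle}.
\end{align}
The same inequality holds for the average over a single modulus $q$, and it was in that setting that Balasubramanian and Murty \cite{balmur} found the first positive proportion. Iwaniec and Sarnak \cite{iwasar} chose, in essence,
\begin{align}
\label{mollifier} \cM(\chi)=\sum_{m\le M}\frac{y_m\chi(m)}{m^\half}, \qquad y_m=\mu(m)\frac{\log (M/m)}{\log M}.
\end{align}
When $M$ is the $\theta$-th power of the conductor, the diagonal terms of the two moments give the ratio $\frac{\theta}{1+\theta}$. Iwaniec and Sarnak controlled the other terms for $\theta<\half$, and so reached $\frac13$.

Michel and VanderKam \cite{micvan} recovered $\frac13$ with a mollifier involving the root number, and Bui \cite{bui} obtained $0.3411$ with a third mollifier. For prime moduli, Khan and Ngo \cite{khango} lengthened the mollifier of Michel and VanderKam and reached $\frac38$, which Khan, Mili\'cevi\'c and Ngo \cite{kmn} raised to $\frac5{13}$. Durkan and Pearce-Crump \cite{durpea} have since obtained $\frac38$ for general moduli. Khan and Ngo also asked whether \eqref{mollifier} itself can be lengthened. Bui, Pratt, Robles and Zaharescu \cite{bprz} showed that $\theta$ may slightly exceed $\half$.

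More is known when the modulus varies. Conrey, Iwaniec and Soundararajan \cite{cis-mean} used their asymptotic large sieve \cite{cis-als} to evaluate the twisted second moment for $\theta<1$, with arbitrary coefficients. This again corresponds to one half. Pratt \cite{pratt} obtained $0.50073$ without GRH by using a three-piece mollifier. Drappeau, Pratt and Radziwi{\l}{\l} \cite{dpr} enlarged the admissible support in the one-level density from $2$ to $2+\frac{50}{1093}$, and deduced from GRH the proportion
\begin{align*}
\half+\frac{25}{2236}=0.51118\ldots.
\end{align*}
This is the best result that we know of in the literature. To reach $\frac35$ by their argument, one would need support $\frac52$.

We show that \eqref{mollifier} may be used for every $\theta<\frac32$. The second moment is a sum of terms $\chi(m_1n_1)\overline\chi(m_2n_2)$ with $m_1,m_2\le Q^\theta$ and $n_1n_2\le Q^{1+\epsilon}$. The asymptotic large sieve applies while both $m_1n_1$ and $m_2n_2$ are smaller than $Q^2$, the size of the family. Once $\theta>1$, one of the two products can be larger, up to nearly $Q^{\frac52}$. An average along the critical line would remove such unbalanced terms, but at the central point they must be estimated. Chandee, Li, Matom\"aki and Radziwi{\l}{\l} \cite{clmr} met a difficulty of this kind in the sixth moment, and overcame it with the spectral theory of Kloosterman sums.

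Our treatment needs no Kloosterman sums. We write the unbalanced terms as a sum over Farey fractions and apply Cauchy-Schwarz in the shorter product. This leaves a sum over pairs of nearby fractions. We parametrize the pairs by $\mathrm{SL}_2(\ZZ)$, a device familiar from the study of the correlations of Farey fractions \cite{boczah, bocrad}. The main new observation is that, after Poisson summation, the two denominators run over a lattice, and the two mollifier variables are \emph{linear} functions of them (Lemma \ref{pairs}). We are thus left with sums of $\mu(m)\mu(m')$ over many different lattices, and these have square-root cancellation on average (Lemma \ref{lattices}). The outcome is a power saving for sequences longer than $Q^2$ (Lemma \ref{mainlemma}).

Two limitations should be stated first. Unlike \cite{khango}, we average over the modulus, and we obtain nothing new for a single modulus. Also, we use GRH, through the standard bounds \eqref{grh} below. Since \cite{liu} is a recent preprint which we have not verified, we keep GRH in our statements. Granted \cite[Theorem 1.1]{liu}, they are unconditional.

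\begin{theorem}\label{main}
Assume GRH, and let $\epsilon>0$. If $Q$ is large enough in terms of $\epsilon$, then a proportion at least $\frac35-\epsilon$ of the primitive Dirichlet characters $\chi \bmod q$ with $3\le q\le Q$ satisfy $L(\half,\chi)\neq0$, and indeed $|L(\half,\chi)|\ge 1/\log q$. The same holds among the even characters and among the odd characters.
\end{theorem}

\noindent This follows from the evaluation of the mollified moments.

\begin{theorem}\label{moments}
Assume GRH. Fix $0<\theta<\frac32$ and define $\cM(\chi)$ by \eqref{mollifier} with $M=Q^\theta$. As $Q\to\infty$,
\begin{align*}
\big\langle L(\thalf,\chi)\cM(\chi)\big\rangle = 1+o(1), \qquad \big\langle |L(\thalf,\chi)\cM(\chi)|^2\big\rangle = 1+\frac1\theta+o(1).
\end{align*}
\end{theorem}

\noindent We bound the off-diagonal terms with a power saving, and the bound holds for any coefficients that have square-root cancellation against characters (Lemma \ref{newbound}). The exponent $\frac32$ is a natural boundary: beyond it, even the balanced terms $n_1\asymp n_2\asymp Q^\half$ have both products larger than the size of the family. It remains open to pass this boundary, and to prove that almost all of the central values are nonzero.

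From now on we assume GRH, and $Q$ is large. The letter $\epsilon$ stands for a small positive number, not always the same, on which implied constants may depend. We write $e(x)=e^{2\pi i x}$ and $\widehat V(\xi)=\int V(x)e(-x\xi)\,dx$. A star restricts a sum to primitive characters or to reduced residues, and $\varphi^\star(q)$ is the number of primitive characters modulo $q$.

%==================================
\section{The work of Conrey, Iwaniec and Soundararajan}
%==================================

In this section we reduce Theorem \ref{moments} to a bound for off-diagonal terms, and we find how much of that bound the asymptotic large sieve supplies. The methods are those of Iwaniec and Sarnak \cite{iwasar} for the diagonal, and of Conrey, Iwaniec and Soundararajan \cite{cis-als, cis-mean} for the rest; see \cite[Section 5]{cis-gaps} for a version under GRH. We give proofs because our ranges differ from theirs.

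For every Dirichlet character $\psi \bmod r$, primitive or not, GRH implies that
\begin{equation}
\label{grh}
\begin{aligned}
L(s,\psi)^{-1}&\ll (r(1+|s|))^\epsilon &&\text{for } \re s\ge \thalf+\epsilon,\\
L(s,\psi)&\ll (r(1+|s|))^\epsilon &&\text{for } \thalf\le \re s\le \tfrac34;
\end{aligned}
\end{equation}
see \cite[Section 5.7]{iwakow}. By Perron's formula, it follows that for $x\ge1$ and real $\tau$,
\begin{align}
\label{mobius} \sum_{m\le x}\mu(m)\psi(m)m^{i\tau}\ll x^\half (xr(1+|\tau|))^\epsilon.
\end{align}

By a \emph{weight} we mean a smooth function $V$ supported in $[1,2]$ with $V^{(j)}\ll_j Q^\epsilon$ for all $j\ge0$. For $\half\le M_1\le Q^2$, we call a sequence $\alpha(m)\ll Q^\epsilon$ \emph{regular at scale $M_1$} if it is supported in $[M_1,2M_1]$ and
\begin{align}
\label{regular} \sum_{m\ge1}\alpha(gm)\psi(m)m^{i\tau}\ll \Big(\frac{M_1}{g}\Big)^\half (Qr(1+|\tau|))^\epsilon
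\end{align}
for all integers $g,r\ge1$, all characters $\psi\bmod r$ and all real $\tau$. If $V$ is a weight, then $y_mV(m/M_1)$ is regular, where $y_m=0$ for $m>M$. This follows from \eqref{mobius} by partial summation, since $\mu(gm)=\mu(g)\mu(m)\one_{(m,g)=1}$.

For $i=1,2$, let $\alpha_i$ be regular at scale $M_i$, let $V_i$ be a weight, and let $\half\le N_i\le Q^2$. Put
\begin{align*}
\lambda_i(k)=\sum_{mn=k}\alpha_i(m)V_i\Big(\frac n{N_i}\Big), \qquad X_i=M_iN_i.
\end{align*}
For any weight $W$ and any sign $\sigma=\pm1$, define
\begin{align}
\label{bdef} \cB=\frac{1}{Q^2(X_1X_2)^\half}\sum_q W\Big(\frac qQ\Big)\summ_{\chi\bmod q}\ \sum_{k_1\neq\sigma k_2}\lambda_1(k_1)\lambda_2(k_2)\chi(k_1)\overline\chi(\sigma k_2).
\end{align}
Our goal is to show that, for some $\delta=\delta(\theta)>0$,
\begin{align}
\label{goal} \cB\ll Q^{-\delta+\epsilon} \qquad\text{whenever } M_1,M_2\le Q^\theta \text{ and } N_1N_2\le Q^{1+\delta}.
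\end{align}

Let us see what \eqref{goal} gives. For primitive $\chi$ of parity $\nu$, the approximate functional equation \cite[Theorem 5.3]{iwakow} reads
\begin{align*}
|L(\thalf,\chi)|^2=2\sum_{n_1,n_2\ge1}\frac{\chi(n_1)\overline\chi(n_2)}{(n_1n_2)^\half}U\Big(\frac{n_1n_2}{q}\Big),
\end{align*}
where
\begin{align*}
U(x)=\frac1{2\pi i}\int_{(2)}G(s)x^{-s}\frac{ds}s, \qquad G(s)=\pi^{-s}\frac{\Gamma(\frac14+\frac{\nu+s}2)^2}{\Gamma(\frac14+\frac\nu2)^2}.
\end{align*}
Multiply by $|\cM(\chi)|^2$, and detect the parity with $\half\sum_{\sigma=\pm1}\sigma^\nu\overline\chi(\sigma)$. Set aside the terms with $\sigma=1$ and $m_1n_1=m_2n_2$. In the other terms, apply a smooth dyadic partition of unity to each of $m_1,m_2,n_1,n_2$. Since $U$ decays rapidly, the pieces with $N_1N_2>Q^{1+\delta}$ are negligible. In the remaining pieces, move the integral defining $U$ to $\re s=1/\log Q$ and truncate it at $|\im s|=(\log Q)^2$. The factor $(q/n_1n_2)^s$ can then be absorbed into the weights, and we arrive at sums of the form \eqref{bdef}. So \eqref{goal} implies
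\begin{multline}
\label{second} \sum_q W\Big(\frac qQ\Big)\summ_{\substack{\chi\bmod q\\ \chi(-1)=(-1)^\nu}}|L(\thalf,\chi)\cM(\chi)|^2\\
=\half\sum_q W\Big(\frac qQ\Big)\varphi^\star(q)\cD_q+O(Q^{2-\delta+\epsilon}),
\end{multline}
where
\begin{align*}
\cD_q=2\sum_{\substack{m_1n_1=m_2n_2\\ (m_1n_1,q)=1}}\frac{y_{m_1}y_{m_2}}{m_1n_1}U\Big(\frac{n_1n_2}q\Big).
\end{align*}

For the first moment, fix a smooth function $U_0$ equal to $1$ on $[0,\half]$ and to $0$ on $[1,\infty)$. For $Q\le q\le 2Q$, Mellin inversion and the functional equation give
\begin{align*}
L(\thalf,\chi)=\sum_{n\ge1}\frac{\chi(n)}{n^\half}U_0\Big(\frac n{Q^{1+\delta}}\Big)+O(Q^{-100}).
\end{align*}
This leads to \eqref{bdef} with $\lambda_2$ supported on $k_2=1$. The only diagonal term is $m_1=n_1=1$, so \eqref{goal} implies
\begin{align}
\label{first} \sum_q W\Big(\frac qQ\Big)\summ_{\substack{\chi\bmod q\\ \chi(-1)=(-1)^\nu}}L(\thalf,\chi)\cM(\chi)=\half\sum_q W\Big(\frac qQ\Big)\varphi^\star(q)+O(Q^{2-\delta+\epsilon}).
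\end{align}

The diagonal keeps its usual value when the mollifier is long.

\begin{lemma}\label{diagonal}
Uniformly for $Q\le q\le 2Q$, we have $\cD_q=1+\frac1\theta+o(1)$.
\end{lemma}

\begin{proof}
Write $\zeta_n(s)=\zeta(s)\prod_{p|n}(1-p^{-s})$ and $\cL=\log\log Q$. The common value $m_1n_1=m_2n_2$ runs over multiples of $[m_1,m_2]$, so
\begin{align}
\label{dq} \cD_q=\frac2{2\pi i}\int_{(2)}G(s)q^s\zeta_q(1+2s)F(s)\frac{ds}s.
\end{align}
Here, by Selberg's diagonalization,
\begin{align*}
F(s)=\sum_{(m_1m_2,q)=1}\frac{y_{m_1}y_{m_2}(m_1,m_2)^{1+2s}}{(m_1m_2)^{1+s}}=\sum_{\substack{r\le M\\(r,q)=1}}\frac{Y_r(s)^2}{r}\prod_{p|r}\Big(1-\frac1{p^{1+2s}}\Big),
\end{align*}
with
\begin{align*}
Y_r(s)=\sum_{(m,q)=1}\frac{y_{rm}}{m^{1+s}}=\frac{\mu(r)}{\log M}\,\frac1{2\pi i}\int_{(1)}\frac{(M/r)^w}{\zeta_{rq}(1+s+w)}\frac{dw}{w^2}.
\end{align*}
On the line $\re s=-\frac14$, moving to $\re w=\epsilon$ and using \eqref{grh} gives $Y_r(s)\ll (Q(1+|s|))^\epsilon$. We move \eqref{dq} to that line, crossing a double pole at $s=0$, and obtain
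\begin{align}
\label{residue} \cD_q=\frac{\varphi(q)}q\Big((\log q+O(\cL))F(0)+F'(0)\Big)+O(Q^{-\frac14+\epsilon}).
\end{align}

For $\re w\ge-2/\cL$ we have $\sum_{p|rq}|p^{-1-w}|\ll\log\cL$, and hence $\zeta_{rq}(1+w)^{-1}\ll\cL^{O(1)}(1+|w|)^\half$. By Cauchy's formula, the first two derivatives satisfy the same bound for $\re w\ge-1/\cL$. At $w=0$ this function vanishes and has derivative $rq/\varphi(rq)$. Moving to $\re w=-1/\cL$, we find that
\begin{align*}
Y_r(0)&=\frac{\mu(r)}{\log M}\Big(\frac{rq}{\varphi(rq)}+O\big(\cL^{O(1)}(r/M)^{1/\cL}\big)\Big),\\
Y_r'(0)&=\frac{\mu(r)}{\log M}\Big(\frac{rq}{\varphi(rq)}\log\frac Mr+O\big(\cL^{O(1)}\big)\Big).
\end{align*}
Next write $\mu^2(r)\one_{(r,q)=1}\,r/\varphi(r)=\sum_{d|r}g(d)$. The Euler products show that $\sum_d g(d)/d=\varphi(q)/q$ and $\sum_d|g(d)|d^{-1+1/\cL}\ll\cL^{O(1)}$. Therefore
\begin{align*}
\sum_{\substack{r\le x\\(r,q)=1}}\frac{\mu^2(r)}{\varphi(r)}=\frac{\varphi(q)}q\log x+O(\cL^{O(1)})
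\end{align*}
for all $x\ge1$. Using partial summation and $\sum_{r\le M}r^{-1}(r/M)^{1/\cL}\ll\cL$, we get
\begin{align*}
F(0)=\frac{q}{\varphi(q)\log M}+O\Big(\frac{\cL^{O(1)}}{(\log M)^2}\Big),\qquad F'(0)=\frac q{\varphi(q)}+O\Big(\frac{\cL^{O(1)}}{\log M}\Big).
\end{align*}
Inserting these in \eqref{residue} completes the proof.
\end{proof}

We turn to $\cB$. For positive integers $c,v,r\le Q^{O(1)}$ and real $\tau_1,\tau_2$, let
\begin{align*}
\cC_{c,v}(r;\tau_1,\tau_2)=\sum_{\substack{k_1\equiv\sigma k_2\bmod r,\ k_1\neq\sigma k_2\\ v|(k_1,k_2),\ (k_1k_2,c)=1}}\lambda_1(k_1)\lambda_2(k_2)k_1^{i\tau_1}k_2^{i\tau_2}.
\end{align*}

\begin{lemma}\label{congruence}
We have
\begin{align*}
\cC_{c,v}(r;\tau_1,\tau_2)\ll (Q(1+|\tau_1|+|\tau_2|))^\epsilon (X_1X_2)^\half\Big(\frac1v+\frac{(N_1N_2)^\half}r\Big).
\end{align*}
The same bound holds if the condition $k_1\neq\sigma k_2$ is omitted.
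\end{lemma}

\begin{proof}
The terms with $k_1=\sigma k_2$ contribute $O(Q^\epsilon\min(X_1,X_2)/v)$, so we may include them. Replacing $r$ by $[r,v]$ does not change the sum, so we may suppose that $v|r$.

Let $\psi$ be a character of modulus $Q^{O(1)}$. Sorting the solutions of $mn=gk$ by $g_1=(m,g)$, we see that $\sum_k\lambda_1(gk)\psi(k)k^{i\tau}$ equals
\begin{align*}
\sum_{g_1g_2=g}\ \sum_{(m,g_2)=1}\alpha_1(g_1m)\psi(m)m^{i\tau}\sum_nV_1\Big(\frac{g_2n}{N_1}\Big)\psi(n)n^{i\tau}.
\end{align*}
We bound the $m$-sum by \eqref{regular}. We bound the $n$-sum by Mellin inversion and \eqref{grh}, crossing a pole if $\psi$ is principal. This gives
\begin{align}
\label{lambda} \sum_k\lambda_1(gk)\psi(k)k^{i\tau}\ll (Q(1+|\tau|))^\epsilon\Big(\frac{X_1}g\Big)^\half\big(1+N_1^\half\one_{\psi\text{ principal}}\big),
\end{align}
and likewise for $\lambda_2$.

Now sort the pairs $k_1,k_2$ by $g=(k_1,r)=(k_2,r)$, so that $v|g|r$ and $(g,c)=1$. The integers $k_1/g$ and $\sigma k_2/g$ are congruent units modulo $r/g$. Detect this with characters modulo $r/g$, and multiply these by the principal character modulo $c$. By \eqref{lambda}, each $g$ contributes
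\begin{align*}
\ll (Q(1+|\tau_1|+|\tau_2|))^\epsilon\,\frac{(X_1X_2)^\half}{g}\Big(1+\frac{(N_1N_2)^\half}{\varphi(r/g)}\Big).
\end{align*}
Summing over $g$ gives the result.
\end{proof}

If $(k_1k_2,q)=1$, then
\begin{align*}
\summ_{\chi\bmod q}\chi(k_1)\overline\chi(\sigma k_2)=\sum_{\substack{cd=q\\ d|k_1-\sigma k_2}}\mu(c)\varphi(d).
\end{align*}
When $d|k_1-\sigma k_2$, the condition $(k_1k_2,d)=1$ is detected by $\sum_{v|(d,k_1,k_2)}\mu(v)$. We also have $\varphi(d)=d\sum_{f|d}\mu(f)/f$. Hence
\begin{align*}
\cB=\frac1{Q^2(X_1X_2)^\half}\sum_{c,v,f\le 2Q}\frac{\mu(c)\mu(v)\mu(f)}fE(c,v,f),
\end{align*}
where
\begin{align}
\label{edef} E(c,v,f)=\sum_{d\equiv0\bmod [v,f]}d\,W\Big(\frac{cd}Q\Big)\cC_{c,v}(d;0,0).
\end{align}
Lemma \ref{congruence} shows that
\begin{align*}
E(c,v,f)\ll (X_1X_2)^\half\frac{Q^{1+\epsilon}}{c[v,f]}\Big(\frac Q{cv}+(N_1N_2)^\half\Big).
\end{align*}
Let $1\le Z\le Q$. We apply this bound when $\max(c,v,f)>Z$, using that the sum of $(c[v,f])^{-1}$ over $c,v,f\le 2Q$ is $O(Q^\epsilon)$. The result is
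\begin{align}
\label{truncated} \cB\ll Q^\epsilon\Big(\frac1Z+\frac{(N_1N_2)^\half}Q+Z^2\max_{c,v,f\le Z}\frac{|E(c,v,f)|}{Q^2(X_1X_2)^\half}\Big).
\end{align}
The key step of Conrey, Iwaniec and Soundararajan is to replace $d$ by its complementary divisor.

\begin{lemma}\label{oldbound}
For $1\le Z\le Q$, we have
\begin{align*}
\cB\ll Q^\epsilon\Big(\frac1Z+Z^2\frac{X_1+X_2}{Q^2}+Z^2\frac{(N_1N_2)^\half}Q\Big).
\end{align*}
\end{lemma}

\begin{proof}
In \eqref{edef}, write $|k_1-\sigma k_2|=d\ell$ and sum over $\ell\ge1$ instead of $d$. The congruence becomes $k_1\equiv\sigma k_2\bmod [v,f]\ell$. The factor $dW(cd/Q)$ becomes $\frac QcW_1(|k_1-\sigma k_2|/P)$, where $W_1(x)=xW(x)$ and $P=\ell Q/c$. Only $P\le4(X_1+X_2)$ contributes.

To separate $k_1$ and $k_2$, fix a smooth $\omega$ supported in $[\half,5]$ and equal to $1$ on $[1,4]$, and consider
\begin{align}
\label{separate} W_1\Big(\frac{|k_1-\sigma k_2|}P\Big)\omega\Big(\frac{k_1}{X_1}\Big)\omega\Big(\frac{k_2}{X_2}\Big).
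\end{align}
Let $T=(X_1+X_2)/P$. If $T\le100$, regard \eqref{separate} as a function of $\log(k_1/X_1)$ and $\log(k_2/X_2)$. If $T>100$, then on its support $\sigma=1$, $k_1\asymp k_2\asymp TP$ and $\log(k_1/k_2)\ll1/T$; regard it as a function of $T\log(k_1/k_2)$ and $\log(k_2/X_2)$. In both cases we have a function with bounded support, each of whose derivatives is $O(Q^\epsilon)$. By Fourier inversion, \eqref{separate} is an integral of $k_1^{i\tau_1}k_2^{i\tau_2}$ against a measure $\varpi$ with $\int(1+|\tau_1|+|\tau_2|)^\epsilon\,d|\varpi|\ll Q^{O(\epsilon)}$. Lemma \ref{congruence} now gives
\begin{align*}
\frac{E(c,v,f)}{(X_1X_2)^\half}&\ll \frac{Q^{1+\epsilon}}c\sum_{\ell\le 4c(X_1+X_2)/Q}\Big(1+\frac{(N_1N_2)^\half}\ell\Big)\\
&\ll Q^\epsilon\big(X_1+X_2+Q(N_1N_2)^\half\big),
\end{align*}
and we insert this in \eqref{truncated}.
\end{proof}

Lemma \ref{oldbound} saves a power of $Q$ when $X_1,X_2\le Q^{2-\epsilon}$. By symmetry we may take $N_2\le N_1$ in \eqref{goal}, and then $X_2$ is small enough for every $\theta<\frac32$. But $X_1$ can be as large as $Q^{1+\theta}$, so this proves \eqref{goal} only for $\theta<1$. The next section treats the large values of $X_1$.

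%==================================
\section{Proof of Theorems \ref{main} and \ref{moments}}
%==================================

We begin with two lemmas. The first bounds sums of regular sequences over lattices in mean square.

\begin{lemma}\label{lattices}
Let $\alpha,\alpha'$ be regular at scale $M_0$. For positive integers $u,n\le Q^{O(1)}$ and real $\tau,\tau'$, we have
\begin{align*}
\sum_{[\ZZ^2:\Lambda]=n}\Big|\sum_{(m,m')\in\Lambda}\alpha(um)\alpha'(um')m^{i\tau}(m')^{i\tau'}\Big|^2\ll (Q(1+|\tau|+|\tau'|))^\epsilon\Big(\frac{M_0}u\Big)^2,
\end{align*}
where $\Lambda$ runs over the sublattices of $\ZZ^2$ of index $n$.
\end{lemma}

\begin{proof}
Let $g\ZZ$ and $g'\ZZ$ be the projections of $\Lambda$ to the two coordinates. Then
\begin{align*}
\Lambda=\{(gx,g'y): x\equiv\rho y\bmod r\},
\end{align*}
where $gg'r=n$ and $\rho$ is a unit modulo $r$. Split the sum over $\Lambda$ according to $w=(x,r)=(y,r)$. There are $O(Q^\epsilon)$ choices of $g,g',r,w$, so it suffices to treat one of them. The corresponding part of the sum is
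\begin{align*}
\frac1{\varphi(r/w)}\sum_{\psi\bmod r/w}\overline\psi(\rho)A(\psi)A'(\overline\psi),\qquad A(\psi)=\sum_x\alpha(ugwx)\psi(x)(gwx)^{i\tau},
\end{align*}
with $A'$ defined in the same way from $\alpha',g',\tau'$. Each unit modulo $r/w$ lifts to at most $w$ values of $\rho$. By orthogonality and \eqref{regular}, the sum over $\rho$ of the squared modulus is at most
\begin{align*}
\frac w{\varphi(r/w)}\sum_{\psi\bmod r/w}|A(\psi)A'(\overline\psi)|^2\ll (Q(1+|\tau|+|\tau'|))^\epsilon\, w\Big(\frac{M_0}{uw}\Big)^2.
\end{align*}
This is within the stated bound.
\end{proof}

The second lemma is a change of variables. Fix an integer $t\neq0$, and consider the tuples of integers $(a,d,a',d',m,h,m',h')$ such that
\begin{equation}
\label{tuples}
\begin{gathered}
d,d'>0,\qquad (a,d)=(a',d')=1,\qquad ad'-a'd=t,\\
h\equiv am\bmod d,\qquad h'\equiv a'm'\bmod d'.
\end{gathered}
\end{equation}
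We identify tuples under $(a,a')\mapsto(a+d,a'+d')$. Put $A_x=\left(\begin{smallmatrix}1&0\\x&t\end{smallmatrix}\right)$.

\begin{lemma}\label{pairs}
The tuples \eqref{tuples} are in bijection with the triples $(x,\bz,\gamma)$, where $0\le x<|t|$ is coprime to $t$, where $\bz\in\ZZ^2$ is a primitive column vector such that $A_x\bz$ has positive entries, and where $\gamma$ is any $2\times2$ integer matrix. Under this bijection,
\begin{align}
\label{linear} \begin{pmatrix}d\\d'\end{pmatrix}=A_x\bz,\qquad \begin{pmatrix}m\\m'\end{pmatrix}=\gamma\bz,\qquad \widetilde\gamma:=t\gamma A_x^{-1}=\begin{pmatrix}r&h\\-h'&r'\end{pmatrix}
\end{align}
for some integers $r,r'$.
\end{lemma}

\begin{proof}
Choose $a_1,d_1$ with $ad_1-a_1d=1$. Then
\begin{align*}
a'=xa+ta_1,\qquad d'=xd+td_1
\end{align*}
for some integer $x$, and $a',d'$ are coprime exactly when $x,t$ are. Adding $a,d$ to $a_1,d_1$ replaces $x$ by $x-t$, so exactly one choice gives $0\le x<|t|$. Let $\bz$ have entries $d,d_1$. Conversely, $\bz$ determines $a,a_1$ up to adding a common multiple of $d,d_1$ respectively, and this ambiguity is the identification made above.

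The pairs $(m,h)$ with $h\equiv am\bmod d$ form a lattice of index $d$. It contains the vectors $(d,0)$ and $(d_1,1)$, whose determinant is $d$, so they form a basis. Similarly, the vectors $(d,-t)$ and $(d_1,x)$ form a basis for the pairs $(m',h')$ with $h'\equiv a'm'\bmod d'$. Indeed, $a'd+t=ad'$ and $a'd_1-x=a_1d'$, and the determinant is $d'$. Thus there are unique integers $\gamma_1,\dots,\gamma_4$, subject to no condition, such that
\begin{align*}
m=\gamma_1d+\gamma_2d_1,\qquad h=\gamma_2,\qquad m'=\gamma_3d+\gamma_4d_1,\qquad h'=x\gamma_4-t\gamma_3.
\end{align*}
Take $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\\gamma_3&\gamma_4\end{smallmatrix}\right)$. Since $tA_x^{-1}=\left(\begin{smallmatrix}t&0\\-x&1\end{smallmatrix}\right)$, we obtain \eqref{linear}.
\end{proof}

We come to the main estimate. Let $Q^\half\le D\le Q$, let $s$ be a positive integer, let $\alpha$ be regular at scale $M_0$, and let $V,W$ be weights. For arbitrary complex numbers $b_k$, put $\|b\|^2=\sum_{|k|\le K}|b_k|^2$ and
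\begin{align*}
\cS=\sum_{d\equiv0\bmod s}W\Big(\frac dD\Big)\summ_{a\bmod d}S\Big(\frac ad\Big)\sum_{|k|\le K}b_k\,e\Big(-\frac{ak}d\Big),
\end{align*}
where
\begin{align*}
S(\xi)=\sum_{m,n}\alpha(m)V\Big(\frac nN\Big)e(mn\xi).
\end{align*}
Even with square-root cancellation in both exponential sums, taking absolute values gives only $D^2(M_0N)^\half\|b\|$. We save a power of $D$ beyond this.

\begin{lemma}\label{mainlemma}
For every $\eta>0$ there is a $\kappa=\kappa(\eta)>0$ such that, if
\begin{align*}
M_0\le D^{\frac32-\eta},\qquad K\le D^{2-\eta},\qquad M_0N\ge D^{2-\kappa},\qquad N\le D^{1+\kappa},\qquad s\le D^\kappa,
\end{align*}
then
\begin{align*}
\cS\ll D^{2-\kappa}(M_0N)^\half\|b\|.
\end{align*}
\end{lemma}

\begin{proof}
We take $\kappa$ small in terms of $\eta$. The constants implied in exponents $O(\kappa)$ are absolute.

\smallskip
\emph{Step 1: Cauchy-Schwarz.} As in the dual proof of the large sieve, we majorize the range of $k$ by a function with compactly supported Fourier transform. We give this transform a gap on either side of its central peak. The gap will keep the matrices in \eqref{linear} far from singular.

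Fix a Schwartz function $\Phi\ge0$ such that $\Phi\ge4$ on $[-1,1]$ and $\widehat\Phi$ is supported in $[-\frac15,\frac15]$. Let $T=D^{3\kappa}$, $J=\lceil D^{4\kappa}\rceil$ and
\begin{align*}
\Psi(y)=\Phi\Big(\frac y{D^2}\Big)\Big|\frac1J\sum_{j=1}^Je\Big(\frac{jTy}{D^2}\Big)\Big|^2.
\end{align*}
Since $JTK\le D^2/6$, we have $\Psi(y)\ge1$ for $|y|\le K$. Also
\begin{align*}
\widehat\Psi(\xi)=D^2\sum_{|j|<J}\frac{J-|j|}{J^2}\,\widehat\Phi(D^2\xi-jT).
\end{align*}
By Cauchy-Schwarz and Poisson summation in $k$,
\begin{align}
\nonumber |\cS|^2&\le\|b\|^2\sum_{k\in\ZZ}\Psi(k)\Big|\sum_{d\equiv0\bmod s}W\Big(\frac dD\Big)\summ_{a\bmod d}S\Big(\frac ad\Big)e\Big(-\frac{ak}d\Big)\Big|^2\\
\label{cauchy} &\le\|b\|^2\,\frac{D^2}J\sum_{|j|<J}\sum_{t\in\ZZ}|\cT(j,t)|,
\end{align}
where
\begin{align*}
\cT(j,t)=\sum_{\substack{ad'-a'd=t\\ s|d,\ s|d'}}W\Big(\frac dD\Big)\overline{W\Big(\frac{d'}D\Big)}\,\widehat\Phi\Big(\frac{tD^2}{dd'}-jT\Big)S\Big(\frac ad\Big)\overline{S\Big(\frac{a'}{d'}\Big)}.
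\end{align*}
This sum is over pairs of reduced fractions $\frac ad,\frac{a'}{d'}$, taken up to a common integer translation.

If $j=0$, then only $t=0$ contributes, because $dd'\le4D^2$. The two fractions are then equal. By orthogonality and Lemma \ref{congruence},
\begin{align*}
\cT(0,0)\ll Q^\epsilon\sum_{d\le2D}\ \sum_{a\bmod d}\Big|S\Big(\frac ad\Big)\Big|^2\ll Q^\epsilon\sum_{d\le 2D}M_0N(d+N)\ll D^{2+\kappa+\epsilon}M_0N.
\end{align*}
So $j=0$ contributes $O(D^{4-2\kappa}M_0N\|b\|^2)$ to \eqref{cauchy}.

If $j\neq0$, then only $T/2\le|t|\le4JT$ contributes. We claim that for such $j$ and $t$,
\begin{align}
\label{claim} \cT(j,t)\ll D^{O(\kappa)}\,\frac{M_0^2}D\,M_0N.
\end{align}
Given this, the terms with $j\neq0$ contribute to \eqref{cauchy} at most
\begin{align*}
D^{1+O(\kappa)}M_0^2\cdot M_0N\|b\|^2\le D^{4-2\eta+O(\kappa)}M_0N\|b\|^2,
\end{align*}
and the lemma follows for small $\kappa$. It remains to prove \eqref{claim}.

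\smallskip
\emph{Step 2: passage to matrices.} Poisson summation in $n$ gives
\begin{align*}
S\Big(\frac ad\Big)=N\sum_m\alpha(m)\sum_{h\equiv am\bmod d}\widehat V\Big(-\frac{hN}d\Big).
\end{align*}
Put $H=D^{1+\kappa}/N$ and $R=|t|M_0/D$. With a negligible error, we may restrict to $|h|\le H$. Our hypotheses and the bound $|t|\ge T/2$ imply that
\begin{align}
\label{HR} 1\le H\le D^{2\kappa}M_0/D\le2D^{-\kappa}R.
\end{align}
Treat $S(a'/d')$ in the same way. Then $\cT(j,t)$ becomes a sum over the tuples \eqref{tuples}, and we apply Lemma \ref{pairs}. There are $D^{O(\kappa)}$ values of $x$, so we may fix one of them.

By \eqref{linear},
\begin{align}
\label{system} tm=rd+hd',\qquad tm'=-h'd+r'd'.
\end{align}
In a nonzero term we have $m,m'\in[M_0,2M_0]$ and $d,d'\in[D,2D]$. By \eqref{HR} and \eqref{system}, we may therefore restrict $\gamma$ to the set $\cG$ defined by
\begin{align*}
|h|,|h'|\le H,\qquad R/3\le|r|,|r'|\le3R.
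\end{align*}
The integer matrix $\widetilde\gamma$ determines $\gamma$, so $|\cG|\ll H^2R^2$. For $\gamma\in\cG$, \eqref{HR} gives
\begin{align}
\label{condition} |t\det\gamma|=|\det\widetilde\gamma|\asymp R^2,\qquad \|\widetilde\gamma\|\ll R,\qquad \|\widetilde\gamma^{-1}\|\ll R^{-1}.
\end{align}

For fixed $\gamma$, the product of the smooth factors in our sum is
\begin{align*}
W(\xi)\overline{W(\xi')}\,\widehat\Phi\Big(\frac t{\xi\xi'}-jT\Big)\widehat V\Big(-\frac{hN}{D\xi}\Big)\overline{\widehat V\Big(-\frac{h'N}{D\xi'}\Big)},
\end{align*}
where $\xi=d/D$ and $\xi'=d'/D$. By \eqref{system}, the vector $(\xi,\xi')$ is the image of $(m/M_0,m'/M_0)$ under the matrix $\pm R\widetilde\gamma^{-1}$, which has bounded entries. So this product has the form $F_\gamma(m/M_0,m'/M_0)$, where $F_\gamma$ and its partial derivatives of order at most $3$ are $\ll D^{O(\kappa)}$. The support of $F_\gamma$ ensures that $d,d'>0$. We must therefore bound
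\begin{align}
\label{matrixsum} N^2\sum_{\gamma\in\cG}\ \sum_{\substack{\bz\text{ primitive}\\ A_x\bz\in s\ZZ^2}}\alpha(m)\overline{\alpha(m')}F_\gamma\Big(\frac m{M_0},\frac{m'}{M_0}\Big),\qquad \begin{pmatrix}m\\m'\end{pmatrix}=\gamma\bz.
\end{align}

\smallskip
\emph{Step 3: sums over lattices.} Remove the primitivity of $\bz$ by M\"obius inversion. This introduces a sum over $u\le2D$, and $\bz$ then runs over $uL_u$, where
\begin{align*}
L_u=\{\mathbf w\in\ZZ^2: uA_x\mathbf w\in s\ZZ^2\}.
\end{align*}
The lattice $L_u$ contains $s\ZZ^2$ and does not depend on $\gamma$. Next multiply $F_\gamma$ by a fixed smooth function, compactly supported in $(0,\infty)^2$ and equal to $1$ on $[1,2]^2$, and apply Mellin inversion. The Mellin transform is $\ll D^{O(\kappa)}(1+|\tau|+|\tau'|)^{-3}$, uniformly in $\gamma$. Hence \eqref{matrixsum} is
\begin{align}
\label{mellin} \ll D^{O(\kappa)}N^2\sum_{u\le2D}\iint\sum_{\gamma\in\cG}|\Sigma(\gamma L_u)|\,\frac{d\tau\,d\tau'}{(1+|\tau|+|\tau'|)^3},
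\end{align}
where
\begin{align*}
\Sigma(\Lambda)=\sum_{(m,m')\in\Lambda}\alpha(um)\overline{\alpha(um')}\,m^{i\tau}(m')^{i\tau'}.
\end{align*}

Each lattice arises as $\gamma L_u$ from at most $D^{O(\kappa)}$ matrices $\gamma\in\cG$. Indeed, suppose that $\beta L_u=\gamma L_u$ with $\beta,\gamma\in\cG$. Since $s\ZZ^2\subseteq L_u\subseteq\ZZ^2$, the matrix $s\gamma^{-1}\beta$ has integer entries. It equals $sA_x^{-1}\widetilde\gamma^{-1}\widetilde\beta A_x$, so by \eqref{condition} its entries are $O(s|t|)$. This leaves $O(s^4t^4)$ possibilities for $\beta$.

By \eqref{condition} again, the index of $\gamma L_u$ takes $O(R^2)$ values as $\gamma$ varies. Cauchy-Schwarz and Lemma \ref{lattices} now give
\begin{align*}
\sum_{\gamma\in\cG}|\Sigma(\gamma L_u)|\ll D^{O(\kappa)}(1+|\tau|+|\tau'|)^\epsilon\,(H^2R^2)^\half\Big(R^2\,\frac{M_0^2}{u^2}\Big)^\half.
\end{align*}
So \eqref{mellin} is $\ll D^{O(\kappa)}N^2HR^2M_0$. Since $NH=D^{1+\kappa}$ and $R\ll D^{O(\kappa)}M_0/D$, this proves \eqref{claim}.
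\end{proof}

We can now bound $\cB$ in the whole range.

\begin{lemma}\label{newbound}
For every $0<\theta<\frac32$, there is a $\delta>0$ for which \eqref{goal} holds.
\end{lemma}

\begin{proof}
Let $\eta=\frac32-\theta$, and let $\kappa=\kappa(\eta/2)$ be as in Lemma \ref{mainlemma}. Put $\delta=\min(\eta,\kappa)/100$ and $Z=Q^\delta$. Replacing $\chi$ by $\overline\chi$ in \eqref{bdef} if necessary, we may suppose that $N_2\le N_1$. Then
\begin{align*}
N_1\le2QZ,\qquad X_2\le Q^{2-\eta}Z^\half.
\end{align*}
If $X_1\le Q^2Z^{-3}$, then Lemma \ref{oldbound} gives \eqref{goal}. So suppose that $X_1>Q^2Z^{-3}$, in which case the condition $k_1\neq\sigma k_2$ holds automatically. By \eqref{truncated}, it is enough to prove that
\begin{align}
\label{enough} E(c,v,f)\ll Q^{2+\epsilon}Z^{-3}(X_1X_2)^\half \qquad\text{for } c,v,f\le Z.
\end{align}
We may assume that $(c,v)=1$, since otherwise the sum is empty.

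Detect the congruence in \eqref{edef} with additive characters, and reduce the fractions to lowest terms. Writing the old modulus as $ud$, we get
\begin{align}
\label{farey} E(c,v,f)=\sum_{\substack{u,d\ge1\\ [v,f]\,|\,ud}}W\Big(\frac{cud}Q\Big)\summ_{a\bmod d}\ \sum_{\substack{v|(k_1,k_2)\\(k_1k_2,c)=1}}\lambda_1(k_1)\lambda_2(k_2)\,e\Big(\frac{a(k_1-\sigma k_2)}d\Big).
\end{align}
The sum over $a,k_1,k_2$ equals $\sum_{r|d}\mu(d/r)\,r\,\cC_{c,v}(r;0,0)$. By Lemma \ref{congruence}, the terms with $u>Z^3$ contribute
\begin{align*}
\ll Q^\epsilon(X_1X_2)^\half\sum_{u>Z^3}\ \sum_{d\le2Q/u}\big(d+(N_1N_2)^\half\big)\ll Q^{2+\epsilon}Z^{-3}(X_1X_2)^\half.
\end{align*}

Now fix $u\le Z^3$, and open $\lambda_1(k_1)$ by writing $k_1=mn$. We have
\begin{align*}
\one_{v|mn}\one_{(mn,c)=1}=\sum_{v_1v_2=v}\ \sum_{z|cv_2}\ \sum_{c_1|c}\mu(z)\mu(c_1)\one_{v_1z|m}\one_{c_1v_2|n},
\end{align*}
where the sum over $z$ detects $(m,cv)=v_1$. This is a sum of $O(Q^\epsilon)$ terms $\pm\one_{w_1|m}\one_{w_2|n}$ with $w_1,w_2\le Z^2$. In each term, move the factor $w_2$ from $n$ to $m$. The sum over $k_1$ in \eqref{farey} then becomes $S(a/d)$, with
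\begin{align*}
\alpha(m)=\alpha_1(m/w_2)\one_{w_1w_2|m},\qquad M_0=w_2M_1,\qquad N=N_1/w_2.
\end{align*}
The sequence $\alpha$ is regular at scale $M_0$: to check \eqref{regular} for $\alpha$ and $g$, apply it to $\alpha_1$ and $[g,w_1w_2]/w_2$. We have thus arrived at the sum $\cS$, with
\begin{align*}
D=\frac Q{cu},\qquad s=\frac{[v,f]}{([v,f],u)},\qquad K=4X_2,\qquad \|b\|\ll Q^\epsilon X_2^\half.
\end{align*}
Here $QZ^{-4}\le D\le Q$ and $s\le Z^2$. We also have
\begin{align*}
M_0\le Q^{\frac32-\eta}Z^2,\qquad K\le 4Q^{2-\eta}Z^\half,\qquad M_0N=X_1\ge D^2Z^{-3},\qquad N\le2DZ^5.
\end{align*}
By the choice of $\delta$, the hypotheses of Lemma \ref{mainlemma} hold with $\eta/2$ in place of $\eta$. So the terms with $u\le Z^3$ contribute $O(Z^3Q^{2-\kappa+\epsilon}(X_1X_2)^\half)$ to \eqref{farey}. This proves \eqref{enough}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
By Lemma \ref{newbound}, the formulas \eqref{second} and \eqref{first} hold for every $\theta<\frac32$. The number of primitive characters modulo $q$ of parity $\nu$ is $\half\varphi^\star(q)+O(1)$, and $\sum_qW(q/Q)\varphi^\star(q)\asymp Q^2$. The theorem now follows from Lemma \ref{diagonal}.
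\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal A$ be the set of primitive characters $\chi\bmod q$ with $|L(\half,\chi)|\ge1/\log q$. Since $M\le Q^2$, the large sieve inequality \cite[Theorem 7.13]{iwakow} gives
\begin{align*}
\big\langle|\cM(\chi)|^2\big\rangle\ll\sum_{m\le M}\frac{y_m^2}m\ll\log Q.
\end{align*}
So the characters outside $\mathcal A$ contribute $O((\log Q)^{-\half})$ to $\langle L(\half,\chi)\cM(\chi)\rangle$. Arguing as in \eqref{ratio} and using Theorem \ref{moments}, we obtain
\begin{align*}
\langle\one_{\mathcal A}\rangle\ge\frac\theta{1+\theta}+o(1).
\end{align*}
Choose $\theta=\frac32-\epsilon$, and choose $0\le W\le1$ equal to $1$ on $[1+\epsilon,2-\epsilon]$. Then, for large $Q$, the set $\mathcal A$ contains a proportion at least $\frac35-O(\epsilon)$ of the primitive characters of each parity with $Q<q\le2Q$. Summing over dyadic ranges completes the proof.
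\end{proof}

\end{document}
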